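\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calU}{{\mathcal U}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title{Non-trapping surfaces that are not lens rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an open set of non-trapping, positively curved metrics on the disc, with concave
boundary, each of which has an infinite-dimensional family of non-trivial deformations with the same
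lens data. The geodesic X-ray transform of these metrics has an infinite-dimensional kernel.
We also show that no positively curved two-sphere is determined by its geodesic flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper takes its starting point from \cite{GUW}, where Guillemin, Uribe and Wang study
perturbations of periodic flows with two degrees of freedom. Moser averaging \cite{Mo} turns the
perturbation into a function on a reduced two-sphere. For the geodesic flow of $S^2$ this function can be
prescribed by inverting a Radon transform. Canonical forms are then obtained by solving a
cohomological equation modulo functions that are invariant under a circle action. We will apply this
scheme to a different question, the lens rigidity problem.

The \emph{lens data} of a compact Riemannian manifold with boundary record, for each geodesic
entering the manifold, its length and its position and direction on exit. The manifold is
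\emph{lens rigid} if these data and the boundary metric determine it up to an isometry fixing the
boundary. The linearized problem, within a conformal class, asks whether the \emph{X-ray transform},
which integrates a function along these geodesics, is injective. Croke and Kleiner \cite{CK} found manifolds that
are not lens rigid, but these contain geodesics that never reach the boundary. It has been
conjectured that non-trapping manifolds are lens rigid; see the survey \cite{SUVZ}. This is known for
simple surfaces \cite{PU}, and for all non-trapping surfaces without conjugate points, whether or not the
boundary is convex \cite{GMT}. There are also positive results in the analytic category \cite{V},
locally near generic metrics having enough geodesics free of conjugate points \cite{SU}, and in dimension
at least three under a convex foliation condition \cite{SUV}. On surfaces with conjugate points, Monard, Stefanov and
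Uhlmann \cite{MSU} showed that singularities can cancel in the X-ray transform, so that its inversion
is unstable.

We will show that the conjecture is false in dimension two, for an open set of metrics.
Our examples have strictly concave boundary. The conjecture is often stated with the additional
hypothesis that the boundary is strictly convex, and we do not settle that version.

In \S 2 we consider a spherical cap $M$ larger than a hemisphere. It contains many great circles.
We will choose a perturbation whose average has no critical points on the corresponding part of the
reduced sphere, and deduce that every perturbed geodesic drifts out of $M$. (Maci\`a and Rivi\`ere
\cite{MR} used a drift of this kind in their study of Schr\"odinger operators on Zoll manifolds.)

In \S 3 we solve the equation
\begin{equation}\label{coh}
Xu+f=h .
\end{equation}
Here $X$ is the geodesic vector field, $h$ is a given function on the unit tangent bundle, and $f$
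is required to be invariant under rotation of the fibers. The flow will no longer be periodic, and
conjugate points will take the place of periodicity. We use the Fourier decomposition of Guillemin and
Kazhdan \cite{GK} and a form of the commutator formula of Pestov and Uhlmann \cite{PU}.

In \S 4 the Nash--Moser theorem converts this into an exact canonical form for perturbations of
the Liouville form. The model for this step is Guillemin's construction of Zoll surfaces \cite{G}.

In \S 5 we prove our main results, Theorems \ref{lens} and \ref{main}. For every metric on $M$ close
to the round one, any small conformal change on a fixed band can be compensated elsewhere in $M$ so that
the lens data stay exactly the same. Likewise, every smooth function on the band extends to an element of the
kernel of the X-ray transform.

Finally, in \S 6 we turn to closed surfaces, and to the question of whether a metric is determined by
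its geodesic flow up to conjugacy. It is in negative curvature \cite{C,O}. The earlier
counterexamples that we know of are very special metrics: Zoll surfaces \cite{G}, the examples of
\cite{CK}, and spheres of revolution, for which see \cite{AM}. We will show that \emph{every} positively
curved sphere has non-trivial deformations with smoothly conjugate flows, depending on arbitrarily many parameters,
and that on any closed surface the same holds for a non-empty open set of metrics. (For the
complementary problem of producing new dynamics by a conformal change of the round metric, see \cite{E}.)

\section{From a periodic flow to a non-trapping flow}

Let $g_0$ be the round metric on the unit sphere $S^2\subset\bbR^3$. Fix $0<a<1$ and let
\[
M=\{x\in S^2\;;\;x_3\le a\}.
\]
We call a metric on $M$ \emph{non-trapping} if the lengths of the geodesic segments contained in $M$
are bounded. Segments tangent to the boundary are included. Since $M$ is compact, this is an
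open condition. All spaces of functions and metrics will carry the $C^\infty$ topology.

The purpose of this section is to prove:

\begin{theorem}\label{nontrap}
There is $\rho\in C^\infty(S^2)$ such that $g_\eps=e^{2\eps\rho}g_0$ is non-trapping on $M$ for all
sufficiently small $\eps>0$.
\end{theorem}

The reduced space of the round geodesic flow is the space of oriented great circles. We identify
it with a two-sphere by means of the unit normal $n$. The circle with normal $n$ reaches the height
$\sqrt{1-n_3^2}$, so it lies in $M$ exactly when
\[
|n_3|\ge 2\delta,\qquad \delta:=\tfrac12\sqrt{1-a^2}.
\]
Write $\rho^{av}(n)$ for the average of $\rho$ over this circle, and let
$\Xi=x_3\partial_{x_1}-x_1\partial_{x_3}$ be the generator of the rotations about the second axis.

\begin{lemma}\label{funk}
There is $\rho\in C^\infty(S^2)$ such that $(\Xi\rho)^{av}(n)\ge 1$ whenever $|n_3|\ge\delta$.
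\end{lemma}

\begin{proof}
The map $\rho\mapsto\rho^{av}$ is the Funk transform. It commutes with rotations, and it multiplies
spherical harmonics of degree $2k$ by $(-1)^k4^{-k}\binom{2k}{k}$, a non-zero number of order
$k^{-1/2}$. It is therefore a bijection on smooth even functions. Choose $\rho$ so that $\rho^{av}$
is a smooth even function equal to $n_1/n_3$ for $|n_3|\ge\delta$. On that set
\[
(\Xi\rho)^{av}=(n_3\partial_{n_1}-n_1\partial_{n_3})\frac{n_1}{n_3}=1+\frac{n_1^2}{n_3^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{nontrap}]
Take $\rho$ as in the lemma. Let $\gamma$ be a unit speed geodesic of $g_\eps$ and put
$\ell(t)=g_\eps(\dot\gamma,\Xi)$. Then $|\ell|\le 2$ for small $\eps$. Since $\Xi$ is a Killing field
of $g_0$,
\[
\dot\ell=\tfrac12(\mathcal L_\Xi g_\eps)(\dot\gamma,\dot\gamma)=\eps\,(\Xi\rho)(\gamma).
\]
On an interval $[t,t+2\pi]$ the curve $\gamma$ stays within $O(\eps)$ of a great circle parametrized
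by arc length, uniformly in $\gamma$ and $t$. If this piece of $\gamma$ lies in $M$ and $\eps$ is
small, the normal of the circle satisfies $|n_3|\ge\delta$. Hence
\[
\ell(t+2\pi)-\ell(t)=2\pi\eps\,(\Xi\rho)^{av}(n)+O(\eps^2)\ge\pi\eps .
\]
So a geodesic segment in $M$ has length at most $8/\eps+2\pi$.
\end{proof}

\begin{remark}\label{explicit}
All that is needed is that $(\Xi\rho)^{av}>0$ for $|n_3|\ge2\delta$. If $a<1/\sqrt2$ one can
take $\rho=-x_1x_3$, for which $(\Xi\rho)^{av}=(n_3^2-n_1^2)/2$.
\end{remark}

\section{The cohomological equation}

In this section and the next, $g_0$ is a metric on $S^2$ and $D\subset B$ are closed subsets of $S^2$.
We will work under one of two assumptions. The first, used in \S 5, is
\begin{equation*}
\tag{R} g_0\text{ is round},\quad D=\{x_3\ge c\},\quad B=\{x_3\ge b\},\quad 0<b<c<1 .
\end{equation*}
The second, used in \S 6, is
\begin{equation*}
\tag{C}
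\begin{gathered}
D=B=\emptyset,\text{ and every geodesic ray of }g_0\\
\text{contains a point conjugate to its origin.}
\end{gathered}
\end{equation*}

Let $\pi:N\to S^2$ be the unit tangent bundle of $g_0$, let $\alpha$ be its Liouville form, and let $V$ generate the
rotation of the fibers. We identify functions on $S^2$ with $V$-invariant functions on $N$. The
words \emph{even} and \emph{odd}, for functions, forms and vector fields, refer to pull-back by the
flip $z\mapsto-z$ of $N$. We write $C^\infty_D(S^2)$ and $C^\infty_D(N)$ for the smooth functions that
vanish on, respectively over, $D$.

For real $\rho\in C^\infty(S^2)$ we identify the unit tangent bundle of $e^{2\rho}g_0$ with $N$ by
rescaling. This preserves $V$, the Liouville form becomes $\alpha_\rho=e^\rho\alpha$, and the
geodesic vector field becomes the Reeb field $X_\rho$ of $\alpha_\rho$. Let $\varphi^\rho_t$ be its
flow, and write $\varphi_t=\varphi_t^0$. The operators $T_th=h\circ\varphi^\rho_{-t}$, which depend on $\rho$, satisfy
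\begin{equation}\label{transport}
X_\rho\int_{t}^{t'}T_rh\,dr=T_th-T_{t'}h .
\end{equation}

Every function on $N$ is a sum of modes $h_m$, $m\in\mathbb Z$, with $Vh_m=imh_m$. We recall from
\cite{GK} that $X_\rho=\eta_++\eta_-$, where $\eta_\pm$ shifts $m$ by $\pm1$. On the mode $m\ge1$ the operator
$\eta_-$ is, up to a non-vanishing factor, the Cauchy--Riemann operator on $m$-differentials. If $\Pi$ is the
projection onto the modes $m\ge1$, then
\begin{equation}\label{comm}
[\Pi,X_\rho]\,v=\eta_+v_0-\eta_-v_1 .
\end{equation}

We denote Sobolev norms by $\norm{\cdot}_s$, and use the terms \emph{tame} and \emph{smooth tame} in
the sense of Hamilton \cite{H}. Differential operators, composition, inversion of diffeomorphisms, and
the passage from a vector field to its flow over a bounded time are smooth tame. The conditions of
having a given parity and of vanishing over $D$ define tame direct summands, the latter by Seeley's
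extension operator. So all the Fr\'echet spaces below are tame.

The main result of this section is the following.

\begin{theorem}\label{linear}
Assume {\rm(R)} or {\rm(C)}. There are an open neighborhood $\calW$ of $0$ in $C^\infty(S^2)$ and smooth
tame families of linear maps $S_\rho$, $R_\rho$, $\rho\in\calW$, with the following property. For
every real even $h\in C_D^\infty(N)$,
\[
X_\rho S_\rho h+R_\rho h=h,
\]
where $S_\rho h\in C^\infty_D(N)$ is real and odd, and $R_\rho h\in C^\infty(S^2)$ is real and
vanishes on $B$.
\end{theorem}

Until the last step of the proof we allow complex $h$ and ignore parity. We also allow $f$ in
(\ref{coh}) to range over the larger space
\[
\calE=\{f\in C^\infty(N)\;;\;f=0\text{ over }B,\ f_m=0\text{ for }|m|\ge2\}.
\]
The neighborhood $\calW$ will be shrunk finitely many times. Let $\calH\subset L^2(N)$ be the subspace
of functions vanishing over $D$. Put $\Omega=\{x_3\le 3b/4\}$ in case (R) and $\Omega=S^2$ in case (C).

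Our first step moves $h$ away from $D$.

\begin{lemma}\label{push}
Every $h\in C^\infty_D(N)$ can be written as $X_\rho u+E_\rho h$, with $u\in C^\infty_D(N)$ and
$E_\rho h$ supported over $\Omega$. Both $u$ and $E_\rho h$ are linear in $h$ and smooth tame in $(\rho,h)$, and
$\norm{E_\rho h}_0\le C\norm h_0$.
\end{lemma}

\begin{proof}
In case (C) take $u=0$. In case (R) we have $X_0^2x_3=-x_3$, so for small $\rho$ we have
$X_\rho^2x_3\le-b/4$ over $\{x_3\ge b/2\}$. A maximal orbit segment over this cap therefore has bounded
length, and on it $x_3$ has exactly one critical point, a non-degenerate maximum. For $z$ over the cap, let
$\varphi^\rho_{-\tau(z)}(z)$ be this highest point. The function $\tau$ solves a non-degenerate scalar
equation, so it is smooth in $z$ and smooth tame in $\rho$. Define
\[
Jh(z)=\int_0^{\tau(z)}T_rh(z)\,dr .
\]
Then $X_\rho Jh=h$, and $J$ is bounded in $L^2$ because $\tau$ is bounded. If $z$ lies over $D$, so does
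the segment from $z$ to the highest point. Hence $Jh$ vanishes over $D$.

Take $\zeta\in C^\infty(S^2)$ supported in $\{x_3>b/2\}$ and equal to $1$ on $\{x_3\ge3b/4\}$.
We set $u=\zeta Jh$ and $E_\rho h=(1-\zeta)h-(X_\rho\zeta)Jh$.
\end{proof}

Conjugate points enter through the next lemma. For $\xi\in T^*_zN$ put
\[
\xi_t=\xi\circ d\varphi_{-t}\in T^*_{\varphi_t(z)}N,\qquad y(t)=\xi_t(V).
\]

\begin{lemma}\label{jacobi}
Suppose that $z$ lies over $\Omega$, $\xi\ne0$ and $\xi(X_0)=0$. Then $y$ has a simple zero $t_0$ such
that $\varphi_t(z)$ lies over $\Omega$ for all $t$ between $0$ and $t_0$.
\end{lemma}

\begin{proof}
The fields $X_0$, $V$ and $H=[V,X_0]$ form a frame, and $[X_0,H]=\kappa V$, where $\kappa$ is the
curvature of $g_0$. Therefore $y'=-\xi_t(H)$ and $y''+\kappa y=0$. So $y$ is a non-trivial solution of the
Jacobi equation, and its zeros are simple. In case (C) it has a zero by Sturm's separation theorem.
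In case (R), the part of a great circle lying in $\Omega$ is connected and contains a closed half circle.
The orbit thus stays over $\Omega$ during a closed time interval of length at least $\pi$ containing $0$,
and $y$ vanishes somewhere in this interval.
\end{proof}

We can now solve (\ref{coh}) up to a smoothing error.

\begin{proposition}\label{parametrix}
Every $h\in C^\infty_D(N)$ can be written as
\[
h=X_\rho u+f+K_\rho h,\qquad u,\ K_\rho h\in C^\infty_D(N),\quad f\in\calE,
\]
where $u$, $f$ and $K_\rho h$ are linear in $h$ and smooth tame in $(\rho,h)$. For some fixed $d$,
all $s$ and all $\rho\in\calW$,
\begin{equation}\label{smoothing}
\norm{K_\rho h}_s\le C_s\,(1+\norm\rho_{s+d})\norm h_0 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{push} we may assume that $h$ is supported over $\Omega$. Fix $z$ over $\Omega$, a chart around $z$,
and $\xi\in T_z^*N\setminus0$. Consider an operator given in the chart by
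\[
Qh(x)=\tilde\chi(x)\int e^{ix\cdot\xi'}q(\xi')\,\widehat{\chi h}(\xi')\,d\xi' .
\]
Here $\chi$ and $\tilde\chi$ are cut-offs supported near $z$, and $q$ is a symbol of order zero that
vanishes near the origin and is supported in a cone around $\xi$. We claim that $k=Qh$ has a decomposition of the
required kind, provided that the supports of the cut-offs, the cone and $\calW$ are small enough.

The proposition follows from this claim. Indeed, for each $z$ finitely many of the cones cover
$T_z^*N\setminus 0$, and $\pi^{-1}(\Omega)$ is compact. Partitions of unity then give
$h=\sum_iQ_ih+Q_0h$. The sum is finite, each $Q_i$ is as in the claim, and the low frequency part $Q_0$ is a
fixed smoothing operator whose values vanish over $B$.

Suppose first that $\xi(X_0)=0$. Take $t_0$ as in Lemma \ref{jacobi}. Choose $t_+$ and $t_-$ close to $t_0$,
on opposite sides of it, with $y(t_+)>0>y(t_-)$. Put $v=\int_{t_+}^{t_-}T_rk\,dr$. By (\ref{transport}),
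$\Pi X_\rho v=\Pi T_{t_+}k-\Pi T_{t_-}k$, and hence
\begin{equation}\label{key}
k=X_\rho\Big(\int_0^{t_+}T_rk\,dr+\Pi v\Big)+[\Pi,X_\rho]v
+\Big((1-\Pi)T_{t_+}k+\Pi T_{t_-}k\Big).
\end{equation}
The orbit segments involved stay close to $\pi^{-1}(\Omega)$, and $\Pi$ acts fiber by fiber. So all
the functions occurring here vanish over a neighborhood of $B$. By (\ref{comm}) the middle term belongs to $\calE$.
It remains to prove (\ref{smoothing}) for the last term.

Near $\varphi_{t_+}(z)$ trivialize $N$ by coordinates $x=(x^1,x^2,\theta)\in\bbR^2\times S^1$ in which
$V=\partial_\theta$, and write $F=\varphi^\rho_{-t_+}$. The Fourier transform of $T_{t_+}k$ at
$\nu=(\nu_1,\nu_2,m)\in\bbR^2\times\mathbb Z$ is
\[
\int I(\nu,\xi')\,q(\xi')\,\widehat{\chi h}(\xi')\,d\xi',\qquad
I(\nu,\xi')=\int e^{i(F(x)\cdot\xi'-x\cdot\nu)}\,\tilde\chi(F(x))\,dx .
\]
Since $y(t_+)>0$, we have $\partial_\theta F\cdot\xi'\ge c_1|\xi'|$ on the supports, for some
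$c_1>0$. For $m\le0$ the $x$-gradient of the phase therefore has length at least $c_1|\xi'|$. Its length is
also at least $|\nu|-C|\xi'|$, and so it is at least $c_2(|\nu|+|\xi'|)$.

Integrate by parts $n$ times in $x$. Each resulting term contains a product of derivatives of $dF$ of total
order at most $n$, and $dF$ is uniformly bounded. By the interpolation inequalities,
\[
|I(\nu,\xi')|\le C_n\,(1+\norm F_{C^{n+1}})\,(1+|\nu|+|\xi'|)^{-n}\qquad(m\le0).
\]
Moreover $\norm F_{C^{n+1}}\le C_n(1+\norm\rho_{C^{n+2}})$. Taking $n=s+4$ and using the
Cauchy--Schwarz inequality, we obtain (\ref{smoothing}) for $(1-\Pi)T_{t_+}k$. The same argument applies to
$\Pi T_{t_-}k$, where $y(t_-)<0$ and $m\ge1$.

Now suppose that $\xi(X_0)\ne0$. In this case we average over a short time. Let
$\mu\in C_c^\infty(\bbR)$ be supported near $0$, with integral one. Then
\[
k=X_\rho\int\mu(t)\int_0^tT_rk\,dr\,dt+\int\mu(t)\,T_tk\,dt ,
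\]
and again everything vanishes over $B$. The Fourier transform of the last term is an integral as above,
now in the variables $(t,x)$, with phase $\varphi^\rho_{-t}(x)\cdot\xi'-x\cdot\nu$. The $t$-derivative of
the phase is $-\xi'(X_\rho)$, which has modulus at least $c_1|\xi'|$. The full gradient thus has
length at least $c_2(|\nu|+|\xi'|)$ for every $\nu$, and we conclude as before.

In both cases the formulas involve only $X_\rho$, the $T_r$ and fixed tame linear maps, so they are smooth tame.
\end{proof}

The remaining obstruction is finite-dimensional. It vanishes because the base is a sphere.

\begin{lemma}\label{dense}
The functions $X_0u+f$, with $u\in C^\infty_D(N)$ and $f\in\calE$, are dense in $\calH$.
\end{lemma}

\begin{proof}
Let $w\in\calH$ be orthogonal to all of them. Since $X_0$ preserves volume, $X_0w=0$ over
$S^2\setminus D$. Also $w_m=0$ over $S^2\setminus B$ for $|m|\le1$.

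In case (R), each great circle meets $S^2\setminus D$ in a connected set of length at least $\pi$. We can
therefore redefine $w$ over $D$ so that it becomes a flow-invariant $L^2$ function on $N$. It is then
invariant under the time $\pi$ map, which is the differential of the antipodal map. This map preserves
the sum of the modes $|m|\le1$. These modes of $w$ vanish over the lower hemisphere, so they vanish everywhere.

In both cases we now have $X_0w=0$ on $N$ and $w_{-1}=w_0=w_1=0$. The first equation says that
$\eta_-w_m=-\eta_+w_{m-2}$ for all $m$. If $m\ge2$ and $w_{m-2}=0$, then $w_m$ is a holomorphic
$m$-differential by Weyl's lemma, and on $S^2$ it must vanish. By induction $w_m=0$ for $m\ge0$.
The same applies to $\bar w$, so $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
By (\ref{smoothing}), $K_\rho$ extends to a compact operator on $\calH$ with values in $C_D^\infty(N)$.
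Let $e_1,\dots,e_p$ be an orthonormal basis of $\ker(1-K_0)$. By Lemma \ref{dense} there are
$u_j\in C^\infty_D(N)$ and $f_j\in\calE$, $1\le j\le p$, such that the $X_0u_j+f_j$ span a complement
to the range of $1-K_0$. Add $\sum\langle h,e_j\rangle u_j$ and $\sum\langle h,e_j\rangle f_j$ to the
functions $u$ and $f$ of Proposition \ref{parametrix}. This gives
\begin{equation}\label{corrected}
X_\rho u+f=(1-G_\rho)h,\qquad G_\rho h=K_\rho h-\sum_j\langle h,e_j\rangle(X_\rho u_j+f_j).
\end{equation}
The operators $G_\rho$ satisfy (\ref{smoothing}), and $1-G_0$ is injective on $\calH$. They are uniformly
bounded on $\calH$ for small $\rho$ and continuous in $\rho$ on a dense subspace, so $G_\rho\to G_0$
strongly as $\rho\to0$.

We claim that $\norm h_0\le C\norm{(1-G_\rho)h}_0$ for all $\rho$ near $0$. If not, there are $\rho_n\to0$
and unit vectors $h_n$ with $h_n-G_{\rho_n}h_n\to0$. The $G_{\rho_n}h_n$ are bounded in $H^1$, so a
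subsequence of the $h_n$ converges. Its limit is a unit vector in $\ker(1-G_0)$, which is impossible.

By the Fredholm alternative $1-G_\rho$ is invertible on $\calH$. From
$(1-G_\rho)^{-1}=1+G_\rho(1-G_\rho)^{-1}$ we see that the inverse preserves $C^\infty_D(N)$ and that
\[
\norm{(1-G_\rho)^{-1}h}_s\le\norm h_s+C_s(1+\norm\rho_{s+d})\norm h_0 .
\]
So the family of inverses is tame, and the resolvent identity shows that it is continuous. A continuous tame
family of inverses of a smooth tame family is smooth tame \cite[Theorem II.3.1.1]{H}. Applying
(\ref{corrected}) to $(1-G_\rho)^{-1}h$, we obtain a smooth tame solution of $X_\rho u+f=h$ with
$u\in C_D^\infty(N)$ and $f\in\calE$.

Finally, let $h$ be real and even. The field $X_\rho$ is real and reverses parity, and the even part of an
element of $\calE$ is a function on $S^2$. We take for $S_\rho h$ the odd part of $\operatorname{Re}u$, and for
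$R_\rho h$ the even part of $\operatorname{Re}f$.
\end{proof}

\section{Canonical forms}

Theorem \ref{linear} can be applied to a function $\sigma\in C^\infty_D(S^2)$, and in general $R_\rho\sigma$
is not $\sigma$. The difference
\begin{equation}\label{P}
P_\rho\sigma:=\sigma-R_\rho\sigma=X_\rho S_\rho\sigma
\end{equation}
is an infinitesimal conformal change that does not affect the flow. We will now put perturbations of the
Liouville form into the canonical form $\alpha_\rho$, and use this freedom to impose side conditions on $\rho$.
From now on functions are real.

Fix $\rho_*\in\calW$, a tame space $\calF$ and a tame linear map $\Lambda:C^\infty_D(S^2)\to\calF$. We assume:
\begin{equation}\label{side}
\text{for $\rho$ near $\rho_*$, $\Lambda P_\rho$ has a smooth tame family of right inverses $\Gamma_\rho$.}
\end{equation}

\begin{theorem}\label{canonical}
Let $\beta$ be an odd one-form on $N$ which equals $\alpha_{\rho_*}$ over $D$, and let $e\in\calF$. If
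$(\beta,e)$ is close enough to $(\alpha_{\rho_*},0)$, there are $\rho\in\rho_*+C^\infty_D(S^2)$ and a
diffeomorphism $\psi$ of $N$, equal to the identity over $D$, such that
\[
\psi^*\alpha_\rho=\beta,\qquad\Lambda(\rho-\rho_*)=e .
\]
The pair $(\rho,\psi)$ depends smoothly on $(\beta,e)$, and it is $(\rho_*,\mathrm{id})$ at
$(\alpha_{\rho_*},0)$.
\end{theorem}

\begin{proof}
We use the following form of the Nash--Moser theorem \cite[Theorem III.1.1.3]{H}. Let $\Phi$ be a smooth
tame map between tame spaces, defined near $0$, with $\Phi(0)=0$. If its derivative has a smooth tame family of
right inverses, then $\Phi$ has a smooth tame right inverse near $0$ that takes $0$ to $0$.

Let $\exp$ be the exponential map of a flip-invariant metric on $N$. If $Z$ is a small even vector field
vanishing over $D$, then $\psi=\exp\circ Z$ is a diffeomorphism that commutes with the flip and is the
identity over $D$. Define
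\[
\Phi(Z,\rho-\rho_*)=\big(\psi^*\alpha_\rho-\alpha_{\rho_*},\ \Lambda(\rho-\rho_*)\big).
\]
The first component is an odd one-form vanishing over $D$. The derivative of $\Phi$ in the direction
$(\dot Z,\dot\rho)$ is
\[
\big(\psi^*(\mathcal L_Y\alpha_\rho+\dot\rho\,\alpha_\rho),\ \Lambda\dot\rho\big),\qquad
Y=\dot\psi\circ\psi^{-1}.
\]
The map $\dot Z\mapsto Y$ is an automorphism of the space of even vector fields vanishing over $D$, and it
and its inverse are smooth tame. It therefore suffices to solve
\begin{equation}\label{linearized}
\mathcal L_Y\alpha_\rho+\dot\rho\,\alpha_\rho=\beta',\qquad\Lambda\dot\rho=e'
\end{equation}
in a smooth tame way, for $e'\in\calF$ and $\beta'$ odd and vanishing over $D$.

The function $h=\beta'(X_\rho)$ is even and vanishes over $D$. Put
\[
\sigma=\Gamma_\rho(e'-\Lambda R_\rho h),\qquad
\dot\rho=P_\rho\sigma+R_\rho h,\qquad u=S_\rho(h-\sigma).
\]
Then $\Lambda\dot\rho=e'$ and $X_\rho u+\dot\rho=h$. The second equation says that
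$\beta'-du-\dot\rho\,\alpha_\rho$ annihilates the Reeb field $X_\rho$. Hence there is a unique vector
field $Y$ with
\[
\alpha_\rho(Y)=u,\qquad\iota_Yd\alpha_\rho=\beta'-du-\dot\rho\,\alpha_\rho .
\]
It is obtained by pointwise linear algebra, it vanishes over $D$, and by uniqueness it is even. Cartan's
formula now gives (\ref{linearized}).
\end{proof}

We will use this theorem with $\beta=\alpha_{\rho_*}$. Then $\psi$ carries one Reeb field to the other, so
\begin{equation}\label{conj}
\psi\circ\varphi^{\rho_*}_t=\varphi^\rho_t\circ\psi\qquad\text{for all }t .
\end{equation}

\section{Relation between the lens data and the metric}

We return to the cap $M=\{x_3\le a\}$ of \S 2. Fix a band
\[
A=\{a_1\le x_3\le a_2\},\qquad 0<a_1<a_2<a .
\]

\begin{theorem}\label{lens}
The round metric on $M$ has an open neighborhood $\calU$ such that the following hold for every $g\in\calU$.
\begin{enumerate}
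\item Every $\sigma\in C^\infty(A)$ is the restriction of a function $f\in C_c^\infty(\interior M)$ whose
integral along every geodesic with endpoints on $\partial M$ is zero.
\item Every sufficiently small $\sigma\in C^\infty(A)$ is the restriction of a function
$\rho_\sigma\in C_c^\infty(\interior M)$ such that $e^{2\rho_\sigma}g$ has the same lens data as $g$. The
two geodesic flows are conjugate by a diffeomorphism which preserves the Liouville forms and is the identity
over a neighborhood of $\partial M$. The map $\sigma\mapsto\rho_\sigma$ is smooth, and $\rho_0=0$.
\item No two of the metrics $e^{2\rho_\sigma}g$ are related by a diffeomorphism that fixes $\partial M$
pointwise.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $0<b<a_1$ and $a_2<c<a$, and let $B$ and $D$ be as in (R). By means of a fixed continuous linear extension
operator, we regard each $\sigma\in C^\infty(A)$ as a function on $S^2$ supported in a fixed compact set
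$A'\subset\{b<x_3<c\}$.

Extend $g-g_0$ to $S^2$, again by a continuous linear operator. By the uniformization theorem and its continuous
dependence on the metric \cite{EE}, there is an isometry
\[
\Psi:(S^2,g)\to(S^2,e^{2\rho_*}g_0)
\]
such that $(\Psi,\rho_*)\to(\mathrm{id},0)$ as $g\to g_0$. We choose $\calU$ so small that
\[
\rho_*\in\calW,\qquad\Psi(A')\subset B\setminus D,\qquad\Psi(\{x_3\ge a\})\subset\interior D,
\]
and we transport $M$, $A$ and $\sigma$ by $\Psi$. Thus we may assume that $g=e^{2\rho_*}g_0$, that
$A\subset B$, that $\sigma\in C^\infty_D(S^2)$, and that $D$ is a neighborhood of $S^2\setminus\interior M$.

For (1) take $f=P_{\rho_*}\sigma$. It equals $\sigma$ on $B$, and in particular it vanishes on $D$. By
(\ref{P}) it is the derivative along the geodesic flow of a function that vanishes over $\partial M$.

For (2) let $\calF$ be the space of smooth functions on $B$ that vanish on $D$, and let $\Lambda$ be restriction to
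$B$. Then $\Lambda P_\rho=\Lambda$, so Seeley's extension operator verifies (\ref{side}). Apply Theorem
\ref{canonical} with $\beta=\alpha_{\rho_*}$ and $e=\sigma|_B$, and set $\rho_\sigma=\rho-\rho_*$.

Let $z$ be a unit vector at a point of $\partial M$. Since $\psi(z)=z$, equation (\ref{conj}) gives
$\varphi^\rho_t(z)=\psi(\varphi^{\rho_*}_t(z))$. Now $\psi$ is a bijection that fixes every vector over $D$.
So if one of the two geodesics is in $D$ at time $t$, the other has the same position and velocity at that
time. In particular they meet $\partial M$ at the same times, at the same points and in the same directions.
The lens data are therefore equal, whichever convention is adopted for tangential contacts.

For (3), such a diffeomorphism would be a conformal automorphism of the disc $(M,g)$ that fixes the boundary
pointwise. It must be the identity, and then the two functions $\sigma$ coincide.
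\end{proof}

For small $\eps$ the metrics $g_\eps$ of Theorem \ref{nontrap} lie in $\calU$, are non-trapping, and have positive
curvature and strictly concave boundary. All these conditions are open. We have therefore proved:

\begin{theorem}\label{main}
On every spherical cap larger than a hemisphere there is an open set of non-trapping, positively curved metrics,
with the round metric in its closure, none of which is lens rigid. Each of them has an infinite-dimensional family of
deformations, supported in the interior, that preserve the lens data and are pairwise inequivalent under
diffeomorphisms fixing the boundary. For each of them the X-ray transform has an infinite-dimensional kernel in
$C_c^\infty(\interior M)$.
\end{theorem}

\begin{remark}
The condition on the size of the cap cannot be relaxed to include smaller caps. On a cap smaller than a hemisphere, metrics near the round one
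are simple, and hence rigid by \cite{PU}. By Remark \ref{explicit}, an explicit real-analytic metric to which
Theorem \ref{main} applies is $e^{-2\eps x_1x_3}g_0$ on $\{x_3\le1/2\}$, for small $\eps>0$. Its deformations
are not analytic, so there is no conflict with \cite{V}.
\end{remark}

\section{Other examples}

Call a metric $g$ on a closed surface \emph{flexible} if for every $k$ there is a smooth family of metrics $g_e$
conformal to $g$, defined for $e$ near $0$ in $\bbR^k$ and equal to $g$ at $e=0$, such that:
\begin{enumerate}
\item the geodesic flows of $g_e$ and $g$ are conjugate by a diffeomorphism preserving the Liouville forms;
\item the parameters $e$ for which $g_e$ lies in any one isometry class form a set of Hausdorff dimension at most six.
\end{enumerate}
The $g_e$ then have the same length spectrum, and the same Birkhoff normal forms at corresponding
closed geodesics.

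Condition (2) holds automatically if $e$ can be recovered by applying a continuous linear map to the logarithm of
the conformal factor. Indeed, an isometry between two of the $g_e$ is a conformal automorphism of $g$. These
automorphisms form a Lie group of dimension at most six, and the set in (2) lies in a smooth image of this group.

\subsection{Spheres with conjugate points}
By Sturm's comparison theorem, assumption (C) holds for every metric of positive curvature.

\begin{theorem}\label{spheres}
Every metric $g_0$ on $S^2$ that satisfies {\rm(C)} is flexible. In particular, every positively curved
two-sphere is flexible.
\end{theorem}

We first show that there are enough infinitesimal deformations.

\begin{lemma}\label{rank}
Under assumption {\rm(C)}, the choices in \S 3 can be made so that $P_0$ has infinite rank.
\end{lemma}

\begin{proof}
For $z\in N$ let $j$ solve the Jacobi equation along the orbit of $z$, with $j(0)=0$ and $j'(0)=1$, so that
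$d\varphi_t(V)=j(t)H+j'(t)V$. Its first positive zero $L(z)$ is a smooth function of $z$. Put
$z^+=\varphi_{L(z)}(z)$. If $z^+=z$ for all $z$, differentiation along $V$ gives $j'(L)=1$. This is impossible,
since $j'(L)<0$. So we can fix $z_0$ with $z_0^+\ne z_0$. We also have $z_0^+\ne-z_0$, because
$\varphi_L(z_0)=-z_0$ would imply $\varphi_{L/2}(z_0)=-\varphi_{L/2}(z_0)$.

A solution of the Jacobi equation that vanishes when the orbit passes through $\pm z_0$ also vanishes at a time when it
passes through $\pm z_0^+$. In Lemma \ref{jacobi} we may therefore always choose $t_0$ so that
\[
\varphi_{t_0}(z)\ne\pm z_0 .
\]
The covector $\xi_{t_0}$ annihilates $V$ and $X_0$. It is thus of the form $\pi^*\omega$, where
$\omega\in T^*S^2$ annihilates the vector $\varphi_{t_0}(z)$. Let $\omega_0\ne0$ be a covector at $\pi(z_0)$ that
annihilates $z_0$. Then $\omega$ is not a multiple of $\omega_0$.

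Now consider the function $v$ in (\ref{key}), with $\rho=0$ and $h\in L^2$. Its wave front set lies in the
set swept out by the microsupport of $Q$ under the lifted flow, for times between $t_+$ and $t_-$. We may assume
that $t_0$ is the only zero of $y$ in this interval. If the microsupport is small, the covectors in this set that
annihilate $V$ are then close to the ray through $\xi_{t_0}$. The mode $v_1$ is obtained by integration over the
fibers. Hence the distribution $\eta_-v_1$ on $S^2$ has wave front set close to the ray through $\omega$, and
we can arrange that it contains neither $\omega_0$ nor $-\omega_0$.

By construction, $R_0h$ is the real part of a finite sum of such terms $-\eta_-v_1$, formed from
$(1-G_0)^{-1}h$, plus a smooth term of finite rank. So $R_0$ extends to a continuous map
$L^2(S^2)\to H^{-1}(S^2)$, and $\omega_0$ never lies in the wave front set of $R_0\sigma$.

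If $P_0$ had finite rank on $C^\infty(S^2)$, then by continuity $\sigma-R_0\sigma$ would be smooth for every
$\sigma\in L^2(S^2)$. No $L^2$ function could then have $\omega_0$ in its wave front set, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spheres}]
Choose $\sigma_1,\dots,\sigma_k$ so that the functions $P_0\sigma_j$ are linearly independent. Define
$\Lambda:C^\infty(S^2)\to\bbR^k$ by taking $L^2$ inner products with these functions. The matrix with columns
$\Lambda P_\rho\sigma_j$ is a Gram matrix when $\rho=0$, so it is invertible for $\rho$ near $0$. This gives
(\ref{side}) with $\rho_*=0$. Theorem \ref{canonical} with $\beta=\alpha$ now provides metrics
$g_e=\exp(2\rho(e))\,g_0$ that satisfy (1). Since $\Lambda\rho(e)=e$, they satisfy (2).
\end{proof}

For example, every triaxial ellipsoid has non-isometric deformations, depending on arbitrarily many parameters,
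whose geodesic flows are all conjugate to Jacobi's integrable flow.

\subsection{Surfaces of any topology}
The deformations of \S 5 can be inserted into any surface.

\begin{theorem}
Every closed connected surface carries a non-empty open set of flexible metrics. In particular, the metrics that are
determined up to isometry by their geodesic flow, or by their length spectrum, are not dense.
\end{theorem}

\begin{proof}
Identify $M$ with a closed disc in the surface. The metrics whose restriction to $M$ lies in $\calU$ form a
non-empty open set. For such a metric, apply Theorem \ref{lens}(2) with $\sigma$ in a $k$-dimensional subspace of
$C^\infty(A)$. Outside $M$, extend $\rho_\sigma$ by zero and the conjugacy by the identity. This gives (1), and (2)
holds because $\sigma=\rho_\sigma|_A$.
\end{proof}

\end{document}
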